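\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ass}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
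\numberwithin{equation}{section}

\title{Leading term geometric optics expansions with glancing boundary layers for quasilinear hyperbolic boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all boundary frequencies at which weakly nonlinear geometric optics is valid for a uniformly stable quasilinear hyperbolic boundary problem. Hernandez \cite{H} justified the leading term in $L^\infty$ at regular frequencies, a class that excludes glancing modes. We prove that solutions stay uniformly Lipschitz on a time interval independent of the wavelength $\eps$, for all data, if and only if every glancing mode has order two, or has order three and the outgoing sign. In that case we construct the leading term and prove $L^\infty$ convergence. The expansion contains nonlinear dispersive boundary layers of widths $\eps^{1/2}$ and $\eps^{2/3}$. Nothing is assumed about resonances, small divisors or elliptic modes. For the compressible Euler equations the result covers every boundary frequency.
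\end{abstract}

\tableofcontents

\section{Introduction}

Write $x=(x',x_d)=(t,y,x_d)$ and $z=x_d\ge0$. This paper concerns the limit $\eps\to0$ in the quasilinear $N\times N$ problem
\begin{equation}\label{orig}
\sum_{j=0}^dA_j(v_\eps)\p_jv_\eps=f(v_\eps),\qquad
b(v_\eps)|_{z=0}=g_0+\eps G\Big(x',\frac{\beta\cdot x'}{\eps}\Big),\qquad
v_\eps=u_0\ \text{ in }t<0 .
\end{equation}
The coefficients are real and smooth, $A_0=I$, $f(u_0)=0$ and $b(u_0)=g_0$. Throughout, $\T=\R/2\pi\mathbb Z$, the function $G\in C_c^\infty(\R^d\times\T;\R^p)$ vanishes for $t\le0$, and $\beta=(\underline\tau,\underline\eta)\in\R^d\setminus0$.

The leading term of $v_\eps-u_0$ was justified in $L^\infty$ by Coulombel, Gu\`es and Williams \cite{CGW} for $\beta$ in the hyperbolic region, and by Hernandez \cite{H} for all regular $\beta$. Here we decide the question for every $\beta$. We give an algebraic condition under which the exact solution exists on a fixed time interval and is uniformly close to an expansion with boundary layers. We then show that without this condition the solution can leave the weakly nonlinear regime in arbitrarily short time.

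\subsection{The problem and its singular formulation}

\subsubsection{The perturbation and the standing assumptions}

Put $v_\eps=u_0+\eps u_\eps$ and move $u_0$ to the origin. For smooth matrices $\cF$ and $B$, the problem becomes
\begin{equation}\label{pb}
\sum_{j=0}^dA_j(\eps u_\eps)\p_ju_\eps=\cF(\eps u_\eps)u_\eps,\qquad
B(\eps u_\eps)u_\eps|_{z=0}=G\Big(x',\frac{\beta\cdot x'}{\eps}\Big),\qquad
u_\eps=0\ \text{ in }t<0.
\end{equation}
We abbreviate $A_j=A_j(0)$ and $L(\tau,\xi)=\tau I+\sum_{j=1}^d\xi_jA_j$. The next three assumptions are those of \cite{CGW,H}, and they are always in force.

\begin{ass}\label{A1}
For $v$ near $0$ and $\xi\in\R^d\setminus0$, the matrix $\sum_{j=1}^d\xi_jA_j(v)$ has real semisimple eigenvalues $\lambda_k(v,\xi)$ of constant multiplicities.
\end{ass}

These eigenvalues and their eigenprojectors are smooth in $(v,\xi)$ and analytic in $\xi$.

\begin{ass}\label{A2}
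The matrix $A_d$ is invertible and has $p$ positive eigenvalues, counted with multiplicity. The matrix $B(0)$ has rank $p$.
\end{ass}

For $\zeta=(\tau-i\gamma,\eta)$ let $H(\zeta)=-A_d^{-1}L(\zeta,0)$. When $\gamma>0$, let $\E^s(\zeta)$ be the sum of the generalized eigenspaces of $H(\zeta)$ for eigenvalues of positive imaginary part. This space has dimension $p$ and extends continuously to $\gamma=0$, $\zeta\ne0$ \cite{Kr,M1}.

\begin{ass}[Uniform stability]\label{A3}
The map $B(0):\E^s(\zeta)\to\C^p$ is invertible for all $\zeta\neq0$ with $\gamma\ge0$.
\end{ass}

\subsubsection{The approximate solution and its normal scales}

\textbf{Admissible boundary frequencies.}
Let $H=H(\beta)$. Let $\Pi^\pm$ be its spectral projectors for $\pm\operatorname{Im}\omega>0$, and put $\E^+=\operatorname{Ran}\Pi^+$. Denote the distinct \emph{real} eigenvalues of $H$ by $\omega_1,\dots,\omega_M$, and set
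\[
\phi_m=\beta\cdot x'+\omega_mz,\qquad L_m=L(\beta,\omega_m)=A_d(\omega_m-H),\qquad K_m=\ker L_m,\qquad \nu_m=\dim K_m .
\]
Let $\pi_m$ be the projector onto $K_m$ along $\operatorname{Ran}L_m$. For exactly one index $k_m$ we have $\underline\tau+\lambda_{k_m}(0,\underline\eta,\omega_m)=0$. As $\det L(\beta,\cdot)$ is a nonzero polynomial, there are an integer $n_m\ge1$ and a real $c_m\ne0$ with
\begin{equation}\label{order}
\underline\tau+\lambda_{k_m}(0,\underline\eta,\omega_m+\xi)=c_m\xi^{n_m}+O(\xi^{n_m+1}).
\end{equation}
The mode $m$ is \emph{hyperbolic} if $n_m=1$, and \emph{glancing of order $n_m$} otherwise. The outgoing hyperbolic modes form the set $\cO=\{m:n_m=1,\ c_m<0\}$.

\begin{defn}
The frequency $\beta$ is \emph{admissible} if for each $m$ either $n_m\le2$, or $n_m=3$ and $c_m<0$.
\end{defn}

By Lemma \ref{stable}, this holds exactly when $e^{iZH}|_{\E^s(\beta)}$ is bounded for $Z\ge0$. A \emph{regular} frequency in the sense of \cite{H} is one near which all eigenvalues of $H(\zeta)$, real or not, are semisimple and of constant multiplicity. It has $n_m=1$ for all $m$, so it is admissible.

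\begin{exam}[Euler equations]\label{euler}
For the isentropic Euler equations at a state with velocity $\mathbf u$, sound speed $c$ and $\mathbf u_d\notin\{0,\pm c\}$, the eigenvalues are $\mathbf u\cdot\xi$ and $\mathbf u\cdot\xi\pm c|\xi|$. The first is never glancing. The others can be glancing only if $\underline\eta\ne0$, and then their second $\xi_d$-derivative is $\pm c|\underline\eta|^2/|\xi|^3\ne0$. Hence \emph{every $\beta\neq0$ is admissible}. Boundary conditions satisfying Assumption \ref{A3} are listed in \cite{H}.
\end{exam}

\begin{exam}
Take $d=2$, $a=\pm2$ and
\[
A_1=\begin{pmatrix}1&0&0\\0&0&0\\0&0&-1\end{pmatrix},\qquad
A_2=\begin{pmatrix}0&1&a\\1&0&1\\a&1&0\end{pmatrix}.
\]
The characteristic polynomial of $\eta A_1+\xi A_2$ is $\lambda^3-(\eta^2+6\xi^2)\lambda-2a\xi^3$, so the system is strictly hyperbolic. Prescribing the component in the positive eigenspace of $A_2$ is strictly dissipative, hence uniformly stable. At $\beta=(0,1)$ there is one mode, with $n_1=3$ and $c_1=-2a$. So $\beta$ is admissible for $a=2$ and is not admissible for $a=-2$.
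\end{exam}

\textbf{The ansatz.}
For a function $g$ of $\theta\in\T$, let $\underline g$ be its mean, $g^*=g-\underline g$, and $\hat g(k)$ its Fourier coefficients. Define
\begin{equation}\label{S}
\cS(Z)g=2\operatorname{Re}\sum_{k\ge1}e^{ik\theta}e^{ikZH}\Pi^+\hat g(k)\quad(Z\ge0),\qquad\qquad h_n=\eps^{1-1/n}\quad(n=1,2,3).
\end{equation}
The operator $\cS(Z)$ decays exponentially in $Z$. To each scale $h_n$ we attach a profile $\sigma^n=(\sigma^n_0,\dots,\sigma_M^n)$, which depends on $X=z/h_n$ and on $(x',\theta)$. The component $\sigma^n_0$ is a mean field, and $\sigma^n_m$ is the amplitude of the phase $\phi_m$. Showing only the normal variable, set
\begin{equation}\label{comp}
\sigma^\eps(z)=\sigma^1(z)+\big[\sigma^2(z/\eps^{1/2})-\sigma^1(0)\big]+\big[\sigma^3(z/\eps^{2/3})-\sigma^2(0)\big].
\end{equation}
The approximate solution is $u^a_\eps(x)=U^a_\eps(x,\beta\cdot x'/\eps)$, where
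\begin{equation}\label{ansatz}
U^a_\eps(x,\theta)=\sigma_0^\eps(z)(x')+\sum_{m=1}^M\sigma^\eps_m(z)\Big(x',\theta+\frac{\omega_mz}{\eps}\Big)+\big(\cS(z/\eps)g_e\big)(x',\theta).
\end{equation}
The $\sigma^n$ and $g_e$ are determined by the \emph{profile equations} \eqref{Pn}--\eqref{BC}. The first bracket in \eqref{comp} affects only glancing modes, and the second only those of order three.

\subsubsection{The singular system and the main theorems}

As in \cite{JMR,W02}, we seek $u_\eps(x)=U_\eps(x,\beta\cdot x'/\eps)$. Let $\tilde A_j(v)=A_d(v)^{-1}A_j(v)$ and $\tilde\cF(v)=A_d(v)^{-1}\cF(v)$. The \emph{singular system} is the case $V=U$ of
\begin{equation}\label{sing}
\begin{gathered}
\p_zU+\sum_{j=0}^{d-1}\tilde A_j(\eps V)\Big(\p_j+\frac{\beta_j}{\eps}\p_\theta\Big)U=\tilde\cF(\eps V)U,\\
B(\eps V)U|_{z=0}=G,\qquad U=0\ \text{ in }t<0 .
\end{gathered}
\end{equation}
Let $\Omega_T=(-\infty,T)\times\R^{d-1}\times\T$. Let $\bH^r_T$ be the space of tuples $a=(a_0,\dots,a_M)$ in $H^r(\Omega_T;\R^N)$ that vanish for $t<0$, where $a_0$ is independent of $\theta$ and, for $m\ge1$, $a_m$ has mean zero and takes values in $K_m$.

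\begin{theo}\label{main}
Let $\beta$ be admissible and let $r\ge d+3$ be an integer. For each $G$ there is $T>0$ with the following properties.

(i) For $0<\eps\le1$ the singular system has a solution $U_\eps$ on $\{t<T\}$, supported in a bounded set independent of $\eps$, and
\[
\sup_{0<\eps\le1}\ \sup_{z\ge0}\ \big(\|U_\eps(z)\|_{H^{r+3}(\Omega_T)}+\|\eps\p_zU_\eps(z)\|_{H^{r+2}(\Omega_T)}\big)<\infty .
\]

(ii) The profile equations have exactly one solution such that each $\sigma^n:[0,\infty)\to\bH^r_T$ is bounded and continuous and $\sigma^1$ has compact support. For $n=2,3$ we have $\sigma^n(X)\to\sigma^{n-1}(0)$ in $\bH^r_T$ as $X\to\infty$.

(iii) $\sup_{z\ge0}\|U_\eps(z)-U^a_\eps(z)\|_{H^r(\Omega_T)}\to0$ as $\eps\to0$.

In particular, on $\{t<T\}$ the gradient $\nabla v_\eps=\eps\nabla u_\eps$ is uniformly bounded, and $\|u_\eps-u^a_\eps\|_{L^\infty}\to0$.
\end{theo}

\begin{theo}\label{sharp}
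If $\beta$ is not admissible, there is a $G$ with the following property. For all $T,\Lambda>0$ and all sufficiently small $\eps$, problem \eqref{pb} has no $H^1$ solution on $\{t<T\}$ with $\|\eps\nabla u_\eps\|_{L^\infty}\le\Lambda$. If the $A_j$ are constant, it also has none with $\|u_\eps\|_{L^\infty}\le\Lambda$.
\end{theo}

\begin{rem}
Parts (ii) and (iii) are proved on any time interval on which (i) holds for small $\eps$. For regular $\beta$ the brackets in \eqref{comp} vanish. We then recover the convergence theorem of \cite{H}, with the slow variable of the elliptic profiles frozen at $z=0$. Like \cite{CGW,H}, we give no rate of convergence.
\end{rem}

\subsection{Role of glancing modes and the layers they produce}

Glancing modes were studied for \emph{semilinear} problems by Williams. He proved convergence in $L^2$ in \cite{W96}. In \cite{W00} he found the layer of width $\eps^{1/2}$ at glancing modes of order two, derived its Schr\"odinger type equation, and justified high order expansions in $L^\infty$. He also gave examples with modes of order at least three in which the lifespan tends to zero. Theorem \ref{sharp} turns the amplification behind those examples into an obstruction valid for every system. Theorem \ref{main} shows that one of the two signs at order three is harmless.

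The \emph{quasilinear} results \cite{CGW,H} rest on the exact solutions constructed in \cite{W02}. There a bound in $L^\infty_zH^{s-1}$ is deduced from a bound in $L^2_zH^s$ by diagonalizing the system near $\beta$. At a glancing mode $H$ has a Jordan block, and the corresponding deduction loses a factor $h_n^{-1/2}$. To our knowledge, even part (i) of Theorem \ref{main} is new at glancing frequencies. Among later works, Kilque \cite{Ki} constructs a leading profile for quasiperiodic data, but excludes glancing frequencies and does not prove convergence. Wang and Williams \cite{WW} treat pulses that graze a curved boundary, for semilinear equations and in the energy norm.

\subsection{Use of local norms and compactness in the error analysis}

A glancing amplitude of order $n$ obeys a dispersive equation on the scale $h_n$. We measure it by averages over short intervals in $z$. Dispersion carries high frequencies across such an interval quickly, so an estimate on intervals of one fixed length loses derivatives. We therefore measure the piece of tangential frequency $\mu$ on intervals of length $h_n\mu^6$. Frequency dependent localization of this kind is used for quasilinear Schr\"odinger equations by Marzuola, Metcalfe and Tataru \cite{MMT}. A normal form removes the derivative loss in the coupling between different modes. We then pass from the scale $1$ to $\eps^{1/2}$, and from there to $\eps^{2/3}$. Each step uses fewer derivatives than the previous one, and the argument closes because all nonlinear estimates are tame.

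Once $U_\eps$ is bounded, we obtain the profiles as limits of rescalings of $U_\eps$, and convergence follows from their uniqueness. This replaces the correctors and the simultaneous Picard iteration of \cite{CGW,H}.

The only result on boundary problems that we use, apart from the continuity of $\E^s$, is Kreiss' theorem with Lipschitz coefficients. See \cite[Chapter 9]{BS} and \cite{M2}, and also \cite[Chapter 7]{CP} for smooth coefficients.

\begin{prop}\label{kreiss}
There is $\delta_0>0$, and for each $\Lambda$ there are $\gamma_0$ and $C$, such that the following holds whenever $|v|\le\delta_0$, $|\nabla v|\le\Lambda$, $\gamma\ge\gamma_0$ and $T\le\infty$. For $f,g\in e^{\gamma t}L^2$, the problem
\[
\sum_jA_j(v)\p_ju-\cF(v)u=f,\qquad B(v)u|_{z=0}=g
\]
on $\{t<T\}$ has a unique solution in $e^{\gamma t}L^2$, and
\[
\gamma\|e^{-\gamma t}u\|_{L^2}^2+\|e^{-\gamma t}u|_{z=0}\|_{L^2}^2\le C\big(\gamma^{-1}\|e^{-\gamma t}f\|_{L^2}^2+\|e^{-\gamma t}g\|_{L^2}^2\big).
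\]
If $T<\infty$, if $v,f,g\in H^\infty$, and if $f,g$ vanish for $t<0$, then $u\in H^\infty$ and $u$ vanishes for $t<0$.
\end{prop}

\section{Profile equations: formulation on three scales}

\subsection{The decomposition into modes}

The two lemmas below hold for every $\beta$. They are an explicit form of the block structure of \cite{Kr,M1}.

\begin{lem}\label{jordan}
There are real matrices $\Gamma_{m,j}$, $1\le j\le n_m$, with range in $K_m$, such that, with $\Gamma_{m,n_m+1}=0$,
\begin{equation}\label{gam}
\Gamma_{m,j}(H-\omega_m)=\Gamma_{m,j+1},\qquad c_m\Gamma_{m,n_m}=\pi_mA_d,\qquad \Gamma_{m,1}=I\ \text{ on }K_m .
\end{equation}
They vanish on the generalized eigenspaces of the other eigenvalues of $H$. We have $\dim\ker(H-\omega_m)^j=j\nu_m$ for $j\le n_m$, and for suitable matrices $C_{m,j}$,
\begin{equation}\label{resol}
I=\Pi^++\Pi^-+\sum_m\Gamma_{m,1}+\sum_m\sum_{j\ge2}C_{m,j}\Gamma_{m,j}.
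\end{equation}
\end{lem}

\begin{proof}
Write $n=n_m$. Let $\pi(\xi)$ be the eigenprojector of $L_m+\xi A_d$ for the eigenvalue \eqref{order}. Expand $\pi_m\pi(\xi)=\sum_{j\geq0}\varpi_j\xi^j$, and put $\varpi_{-1}=0$. Comparing powers of $\xi$ in the eigenvalue equation gives
\[
\varpi_jL_m+\varpi_{j-1}A_d=0\quad(0\le j<n),\qquad \varpi_nL_m+\varpi_{n-1}A_d=c_m\pi_m .
\]
Since $A_d(H-\omega_m)=-L_m$, the matrices $\Gamma_{m,j}=c_m^{-1}\varpi_{n-j}A_d$ satisfy \eqref{gam}. They vanish on the other generalized eigenspaces because $\Gamma_{m,j}(H-\omega_m)^n=0$.

Their common kernel is $H$-invariant and meets $K_m$ trivially. So $(\Gamma_{m,j})_j$ is injective on the generalized eigenspace of $\omega_m$. That space has dimension $n\nu_m$, the order of vanishing of $\det L(\beta,\cdot)$ at $\omega_m$. Hence $(\Gamma_{m,j})_j$ identifies it with $K_m^n$ and turns $H-\omega_m$ into the shift. This gives the dimensions. It also shows that the common kernel of all $\Gamma_{m,j}$ with $j\geq2$ is $\operatorname{Ran}(\Pi^++\Pi^-)\oplus\bigoplus_mK_m$. The matrix $I-\Pi^+-\Pi^--\sum_m\Gamma_{m,1}$ vanishes there, and \eqref{resol} follows.
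\end{proof}

\begin{lem}\label{stable}
Let $\kappa_m=(n_m+1)/2$ if $n_m$ is odd and $c_m>0$, and $\kappa_m=\lfloor n_m/2\rfloor$ otherwise. Then
\[
\E^s(\beta)=\E^+\oplus\bigoplus_m\ker(H-\omega_m)^{\kappa_m}\ \supset\ \E':=\E^+\oplus\bigoplus_{m\notin\cO}K_m ,
\]
and $\E^s(\beta)=\E'$ if and only if $\beta$ is admissible.
\end{lem}

\begin{proof}
For small $\gamma>0$, the eigenvalues of $H_\gamma=H(\underline\tau-i\gamma,\underline\eta)$ near $\omega_m$ are $\omega_m+\xi$ with $c_m\xi^{n_m}(1+O(\xi))=i\gamma$. There are $n_m$ simple roots $\xi$, and each gives a semisimple eigenvalue of multiplicity $\nu_m$. Exactly $\kappa_m$ of the roots have positive imaginary part. The sum of the corresponding eigenspaces has dimension $\kappa_m\nu_m$, and is annihilated by $\prod_{\operatorname{Im}\xi>0}(H_\gamma-\omega_m-\xi)$. Any limit of it as $\gamma\to0$ thus lies in $\ker(H-\omega_m)^{\kappa_m}$, and equals that space by dimension. Finally, $\kappa_m=0$ exactly for $m\in\cO$, and admissibility means that all $\kappa_m\le1$.
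\end{proof}

\subsection{The system for the individual profiles}

From here to the end of Section \ref{error}, $\beta$ is admissible. Put $\cM(V)=A_d\sum_{j<d}\beta_j\,d\tilde A_j(0)V$. Taylor expansion of \eqref{sing} shows that, for any $\gamma\ge0$, the function $W=e^{-\gamma t}U$ satisfies
\begin{gather}
A_d\p_zW+\eps^{-1}L(\beta,0)\p_\theta W=-E,\label{fast}\\
E=\mathbb AW+\cM(V)\p_\theta W-\cF(0)W-\eps\cR,\qquad \mathbb A=\gamma+\sum_{j=0}^{d-1}A_j\p_j .\label{E}
\end{gather}
Here $\cR$ is linear in $(W,\p_{x'}W,\p_\theta W)$, with coefficients that are smooth in $(\eps,V)$ and vanish at $V=0$.

Differentiating the eigenvalue equation at $(0,\underline\eta,\omega_m)$ gives the identities of Lax \cite{Lax}:
\begin{equation}\label{lax}
\pi_m\Big(\sum_{j=0}^{d-1}A_j\p_j\Big)\pi_m=\cT_m\pi_m,\qquad \pi_m\cM(V)\pi_m=\ell_m(V)\pi_m .
\end{equation}
Here $\cT_m=\p_t+\sum_{j=1}^{d-1}(\p_{\xi_j}\lambda_{k_m})\p_j$ and $\ell_m(V)=d_v\lambda_{k_m}V$ are real and scalar. For the second identity, note that $\cM(V)$ differs from the $v$-derivative of $\sum_{j<d}\beta_jA_j(v)+\omega_mA_d(v)$ by $(dA_d(0)V)A_d^{-1}L_m$, which vanishes on $K_m$.

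\medskip
\textbf{Resonances.}
For $a\in\bH^r_T$ put $\cU[a](\theta,Z)=a_0+\sum_{m\geq1}a_m(\theta+\omega_mZ)$. On almost periodic functions of $Z$ define
\[
\mathbf E_0F=\lim_{R\to\infty}\frac1R\int_0^R\underline F(Z)\,dZ,\qquad
\mathbf E_mF=\lim_{R\to\infty}\frac1R\int_0^R\pi_mF^*(\theta-\omega_mZ,Z)\,dZ .
\]
For $0\le m\le M$ set
\[
\cP_m(a)=\mathbf E_m\Big(\sum_{j<d}A_j\p_j\cU+\cM(\cU)\p_\theta\cU-\cF(0)\cU\Big),\qquad \cU=\cU[a].
\]
These maps are continuous from $\bH^r_T$ to $H^{r-1}(\Omega_T)$, and bounded on bounded sets. By \eqref{lax},
\begin{equation}\label{Pm}
\begin{aligned}
\cP_0(a)&=\sum_{j<d}A_j\p_ja_0+\sum_{m\ge1}\underline{\cM(a_m)\p_\theta a_m}-\cF(0)a_0,\\
\cP_m(a)&=\cT_ma_m+\big(\ell_m(a_0+a_m)\p_\theta a_m\big)^*+I_m(a,a)-\pi_m\cF(0)a_m\qquad(m\ge1),
\end{aligned}
\end{equation}
where
\[
I_m(a,b)=\sum ik''\,\pi_m\cM\big(\hat a_{m'}(k')\big)\,\hat b_{m''}(k'')\,e^{i(k'+k'')\theta}.
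\]
The sum runs over $m',m''\geq1$ with $m,m',m''$ distinct, and over nonzero $k',k''$ satisfying the resonance relation $k'(\omega_{m'}-\omega_m)+k''(\omega_{m''}-\omega_m)=0$.

For fixed $m,m',m''$, the integers $k'$, $k''$ and $k'+k''$ are fixed nonzero multiples of one another. As in \cite{CGW}, the derivative can therefore be put on either factor, and Parseval's identity gives, for each $x'$,
\begin{equation}\label{res}
\|I_m(a,b)\|_{L^2(\T)}+\|I_m(b,a)\|_{L^2(\T)}\le C\|\p_\theta a\|_{L^\infty(\T)}\|b\|_{L^2(\T)} .
\end{equation}

\textbf{Interior equations.}
Set $n_0=1$ and $c_0=A_d$, and let $\p_\theta^{-1}$ denote the primitive with mean zero. For $n=1,2,3$, the profile $\sigma=\sigma^n(X)$ must solve the \emph{system of level $n$}:
\begin{equation}\label{Pn}
\begin{cases}
\p_X\sigma_m=0&\text{if }n_m<n,\\
c_m\p_\theta^{1-n}\p_X^n\sigma_m+\cP_m(\sigma)=0&\text{if }n_m=n,\\
\cP_m(\sigma)=0&\text{if }n_m>n.
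\end{cases}
\end{equation}

\textbf{Boundary equations.}
By Lemma \ref{stable}, $B(0):\E'\to\C^p$ is invertible. So for $k\ge1$ there are unique $\hat g_e(k)\in\E^+$ and $\hat g_m(k)\in K_m$, for $m\geq1$, $m\notin\cO$, such that
\begin{equation}\label{gm}
B(0)\Big(\hat g_e(k)+\sum_{m\notin\cO}\hat g_m(k)\Big)=\hat G(k)-B(0)\sum_{m\in\cO}\widehat{\sigma_m^1(0)}(k).
\end{equation}
Let $g_e$ and $g_m$ be the real functions of mean zero with these coefficients. We require
\begin{equation}\label{BC}
\begin{gathered}
B(0)\sigma^1_0(0)=\underline G,\qquad \sigma^{n_m}_m(0)=g_m\quad(m\ge1,\ m\notin\cO),\\
\sigma_m^n(0)=\sigma_m^{n-1}(0)\quad(n_m<n).
\end{gathered}
\end{equation}
Thus $\sigma^1$ solves a closed problem, which supplies the data for $\sigma^2$ and then for $\sigma^3$.

\begin{rem}
At a glancing frequency of the Euler equations, $M=2$ and $I_m=0$. The acoustic layer solves the Zabolotskaya--Khokhlov equation
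$\p_\theta\big(\cT_m\sigma_m+\ell_m(\sigma_0+\sigma_m)\p_\theta\sigma_m\big)+c_m\p_X^2\sigma_m=0$, with Dirichlet data at $X=0$. In general, resonances can create glancing waves in the interior. Then $\sigma^2$ and $\sigma^3$ need not decay as $X\to\infty$, which is why we work with bounded solutions.
\end{rem}

\subsection{Uniqueness of the profiles}

\begin{prop}\label{uniq}
(i) Let $n\in\{2,3\}$, and let $J$ be $\R$ or $[0,\infty)$. Let $\sigma,\tilde\sigma:J\to\bH^r_T$ be bounded continuous solutions of \eqref{Pn} whose components with $n_m<n$ agree. If $J=[0,\infty)$, suppose also that $\sigma_m(0)=\tilde\sigma_m(0)$ for $n_m=n$. Then $\sigma=\tilde\sigma$.

(ii) The profile equations have at most one solution in the class of Theorem \ref{main}(ii).
\end{prop}

\begin{proof}
Use the scalar product and norm of $L^2(\Omega_T,e^{-2\gamma t}dx'd\theta)$, and let $w=\sigma-\tilde\sigma$. By \eqref{Pm}, \eqref{res} and integration by parts,
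\begin{equation}\label{accr}
\big(\cP_m(\sigma)-\cP_m(\tilde\sigma),w_m\big)\ge\gamma\|w_m\|^2-C\|w\|^2\qquad(m\ge1),
\end{equation}
with $C$ independent of $\gamma$ and $X$.

(i) If $n_m=n$, the equation shows that $\p_X^nw_m$ is bounded and continuous with values in $L^2$. The same then holds for the lower $X$-derivatives. Let $\chi=1/\cosh(X/R)$ with $R\ge1$, so that $|\chi'|+|\chi''|\le2\chi/R$. Put $v=\p_\theta^{-1}w_m$. Since $\p_\theta^{-1}$ is skew-adjoint,
\begin{align*}
\int_J\chi\,(\p_\theta^{-1}w_m'',w_m)&=-\int_J\chi'(v',w_m)&&(n=2),\\
\int_J\chi\,(\p_\theta^{-2}w_m''',w_m)&=-\tfrac12\|v'(0)\|^2+\tfrac12\int_J(3\chi'v''+\chi''v',v)&&(n=3).
\end{align*}
The boundary term is absent if $J=\R$. Otherwise it becomes nonnegative after multiplication by $c_m<0$. Sum \eqref{accr} over $n_m\ge n$ and fix $\gamma$ large. We get
\[
\int_J\chi\|w\|^2\le \frac CR\int_J\chi\|w\|\le \frac{C'}{R^{1/2}}\Big(\int_J\chi\|w\|^2\Big)^{1/2}.
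\]
Letting $R\to\infty$ gives $w=0$.

(ii) By (i) it is enough to treat $\sigma^1$. For $m\ge1$, \eqref{accr} gives
\[
\gamma\int\|w_m\|^2-\tfrac12c_m\|w_m(0)\|^2\le C\int\|w\|^2,
\]
where the boundary term occurs only if $n_m=1$. By \eqref{gm}, the incoming traces of $w$ are bounded by the outgoing ones. Giving the outgoing modes a large fixed weight, we obtain $\gamma\sum_{m\ge1}\int\|w_m\|^2\le C\int\|w\|^2$. After an integration by parts in $\theta$, the quadratic terms in the equation for $w_0$ are $O(\|w\|)$. So Proposition \ref{kreiss} with $v=0$ gives $\gamma\int\|w_0\|^2\le C\int\|w\|^2$. Hence $w=0$ for large $\gamma$.
\end{proof}

\section{Uniform estimates for the singular system}

\subsection{Estimates in the normal variable}

Write $\|\cdot\|_l$ for the $H^l$ norm in $(x',\theta)$, and $\|\cdot\|=\|\cdot\|_0$. In $L^2H^l$ and $L^\infty H^l$, the outer variable is $z\ge0$. For $\rho>0$ set
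\[
|W|_{\rho,l}=\sup_{z_0\ge0}\Big(\frac1\rho\int_{z_0}^{z_0+\rho}\|W(z)\|_l^2\,dz\Big)^{1/2},\qquad|W|_\rho=|W|_{\rho,0}.
\]
Then
\begin{equation}\label{scales}
\begin{gathered}
|W|_{\rho,l}\le\|W\|_{L^\infty H^l},\qquad|W|_{\rho,l}\le\rho^{-1/2}\|W\|_{L^2H^l},\\
|W|_\rho\le2\max\big(1,(\rho'/\rho)^{1/2}\big)|W|_{\rho'} .
\end{gathered}
\end{equation}
We shall also use
\begin{equation}\label{crit}
\eps^{1/n}h_n^{-1/2}=\eps^{(3-n)/(2n)}\le1\qquad(n\le3).
\end{equation}

\begin{lem}\label{chain}
Let $Y_1,\dots,Y_n$ take values in a Hilbert space. Suppose that $hY_j'=Y_{j+1}+F_j$ on an interval $J$ of length $h$, where $Y_{n+1}=0$. Then
\[
\sup_J\sum_j\|Y_j\|^2\le\frac{C_n}h\int_J\Big(\|Y_1\|^2+\sum_j\|F_j\|^2\Big).
\]
\end{lem}

\begin{proof}
Rescale to $h=1$. The solution with the same sources and zero initial value is bounded by $C\|F\|_{L^2(J)}$. After subtracting it, $Y_1$ is a polynomial of degree less than $n$, and $Y_j=Y_1^{(j-1)}$. The coefficients of such a polynomial are bounded by its $L^2(J)$ norm.
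\end{proof}

Let $\cD_m=\p_z-\eps^{-1}\omega_m\p_\theta$. Equation \eqref{fast} reads $A_d\cD_mW+\eps^{-1}L_m\p_\theta W=-E$. By \eqref{gam},
\begin{equation}\label{ladder}
\cD_m\Gamma_{m,j}W=\eps^{-1}\p_\theta\Gamma_{m,j+1}W-\Gamma_{m,j}A_d^{-1}E .
\end{equation}
With $n=n_m$, define
\[
Y_{m,j}(z,\theta)=\eps^{(1-j)/n}\,\p_\theta^{j-1}\Gamma_{m,j}W^*(z,\theta-\omega_mz/\eps).
\]
Then
\begin{equation}\label{Yeq}
h_n\p_zY_{m,j}=Y_{m,j+1}-\eps^{1-j/n}\,\p_\theta^{j-1}\Gamma_{m,j}A_d^{-1}E^*(z,\theta-\omega_mz/\eps).
\end{equation}

\begin{lem}\label{normal}
Let $W\in L^\infty H^{l+3}$ and $E\in L^\infty H^{l+2}$ be real and satisfy \eqref{fast}. Then, with $C,c_*>0$ independent of $\eps\le 1$,
\begin{gather}
\|Y_{m,j}\|_{L^\infty H^l}\le C\big(|W|_{h_{n_m},l}+|E|_{h_{n_m},l+2}\big),\label{Yest}\\
\big\|(\Pi^++\Pi^-)W^*(z)-\cS(z/\eps)W(0)\big\|_l\le C\int_0^\infty e^{-c_*|z-z'|/\eps}\|E(z')\|_l\,dz'.\label{ell}
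\end{gather}
\end{lem}

\begin{proof}
The first bound is Lemma \ref{chain} applied to \eqref{Yeq}. For the second, note that $\p_z\hat W(k)=ik\eps^{-1}H\hat W(k)-A_d^{-1}\hat E(k)$. For $k\ge1$ and $Z\ge0$ we have $|e^{\pm ikZH}\Pi^\pm|\le Ce^{-c_*Z}$, whether or not $H$ is semisimple. Apply Duhamel's formula from $0$ to $\Pi^+\hat W(k)$, and from $+\infty$ to $\Pi^-\hat W(k)$. Negative $k$ follow by conjugation.
\end{proof}

\subsection{A local energy estimate for glancing modes}

In the rest of this section, $(x',\theta)$ ranges over $\R^d\times\T$. Given $\mu\ge1$, let $\mathbf P$ be the orthogonal projector onto functions of $\theta$-mean zero whose $(x',\theta)$-frequencies have size at most $2\mu$. Fix a glancing mode, omit the index $m$, and write $h=h_n$.

\begin{lem}\label{local}
There are $\gamma_1$ and $C_0$, independent of $\eps,\gamma,\mu,\rho$, such that the following holds for $\mu\ge\gamma\ge\gamma_1$ and $\rho\ge h\mu^6$. Let $\alpha(x,\theta)$ be real and scalar, with $|\alpha|+|\p_\theta\alpha|\le1$. Let $b_j\in H^1(\R_+;L^2)$ be real, with $\mathbf Pb_j=b_j$ and
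\begin{equation}\label{block}
h\cD b_j=\p_\theta b_{j+1}+e_j\quad(j<n),\qquad
ch\cD b_n+\mathbf P(\gamma+\cT+\alpha\p_\theta)b_1=f+e_n .
\end{equation}
Then
\[
|b_1|_\rho\le C_0\big(\gamma^{-1}|f|_\rho+h^{-1/2}\|e\|_{L^2L^2}+\|b_1(0)\|\big).
\]
\end{lem}

\begin{proof}
Let $\chi=e^{-|z-z_0|/\rho}$ and $\Theta=\|b_1\|^2+\gamma^{-2}\|f\|^2+\|e\|^2$. The functions $\p_\theta^{j-1}b_j(z,\theta-\omega z/\eps)$ satisfy the system of Lemma \ref{chain}. Since $n\le3$ and $\gamma\le\mu$, the sources have norm at most $C\mu^3\Theta^{1/2}$. Also $\|b_j\|\le\|\p_\theta^{j-1}b_j\|$, and $\chi$ varies by a bounded factor on intervals of length $h$. Therefore
\begin{equation}\label{ball}
\int\chi\|b\|^2+h\chi(0)\|b(0)\|^2\le C\mu^6\int\chi\Theta .
\end{equation}

Define the flux $\Phi=c(b_2,b_1)$ if $n=2$, and $\Phi=c(b_3,b_1)+\frac c2\|b_2\|^2$ if $n=3$. As $\p_\theta$ and $\cT$ are skew-adjoint, \eqref{block} gives
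\[
h\Phi'+\gamma\|b_1\|^2-\tfrac12\big((\p_\theta\alpha)b_1,b_1\big)=(f,b_1)+O(\|e\|\|b\|).
\]
Because $c<0$ when $n=3$, we have $\Phi(0)\le C\|b_1(0)\|\|b(0)\|$. Multiply by $\chi$ and integrate:
\[
(\gamma-1)\int\chi\|b_1\|^2\le\int\chi\big(\|f\|\|b_1\|+C\|e\|\|b\|\big)+\frac{Ch}\rho\int\chi\|b\|^2+Ch\chi(0)\|b_1(0)\|\|b(0)\| .
\]
Now use $h/\rho\le\mu^{-6}$ and $\|e\|\|b\|\le\mu^6\|e\|^2+\mu^{-6}\|b\|^2$, and split the boundary term in the same way. By \eqref{ball}, for large $\gamma$,
\[
\gamma\int\chi\|b_1\|^2\le \frac C\gamma\int\chi\|f\|^2+C\mu^6\|e\|_{L^2L^2}^2+Ch\mu^6\|b_1(0)\|^2 .
\]
Divide by $\gamma\rho$, use $\int\chi\|f\|^2\le C\rho|f|_\rho^2$, and take the supremum over $z_0$.
\end{proof}

\subsection{The linearized singular system}

Fix an even smooth cutoff $\varphi$, equal to $1$ on the unit ball and supported in the ball of radius $2$. With $D=D_{x',\theta}$, set
\[
P_\gamma=\varphi(D/\gamma),\qquad P_\mu=\varphi(D/\mu)-\varphi(2D/\mu)\quad(\mu=2\gamma,4\gamma,\dots).
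\]
Sums and suprema over $\mu$ run through $\gamma,2\gamma,4\gamma,\dots$. Put
\[
q=r+3,\qquad s_3=q+7,\qquad s_2=q+14,\qquad s=q+17,
\]
and define
\begin{gather*}
[W]_n=\sup_\mu\mu^{s_n}|P_\mu W|_{h_n\mu^6}\qquad(n=2,3),\\
\tn W=\|W\|_{L^2H^s}+\|W(0)\|_s+[W]_2+[W]_3+\|W\|_{L^\infty H^q}+\|\eps\p_zW\|_{L^\infty H^{q-1}} .
\end{gather*}
By \eqref{scales},
\begin{equation}\label{embed}
|W|_{h_n,s_n-4}\le C\sum_\mu\mu^{s_n-4}\mu^3|P_\mu W|_{h_n\mu^6}\le C[W]_n .
\end{equation}

Let $V\in H^\infty$ be real and compactly supported in $t$, with $\tn V$ small. On each surface $\theta=\vartheta+\beta\cdot x'/\eps$, system \eqref{sing} is the problem of Proposition \ref{kreiss} with $v=\eps V(x,\vartheta+\beta\cdot x'/\eps)$. This $v$ satisfies $|v|\le\delta_0$ and $|\nabla v|\le1$ uniformly in $\eps$. Solving for each $\vartheta$, and differentiating in this parameter, we obtain a solution $U$ of \eqref{sing} that is $H^\infty$ on every set $\{t<T\}$. For large $t$ the coefficients are constant, so Proposition \ref{kreiss} applied to the derivatives gives $W=e^{-\gamma t}U\in H^\infty$.

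\begin{prop}\label{linear}
There are $\gamma$, $\delta>0$ and $C$, independent of $\eps\in(0,1]$, such that $\tn V\le\delta$ implies $\tn W\le C\|e^{-\gamma t}G\|_s$.
\end{prop}

\begin{proof}
We choose $\gamma$ first and then $\delta$. Constants $C_0$ are independent of $\gamma$, constants $C$ may depend on $\gamma$, and neither depends on $\delta$, $\eps$ or $\mu$. Let
\[
\cN=\|e^{-\gamma t}G\|_s+\delta\tn W .
\]
It suffices to prove $\tn W\le C\cN$. Note that $\tn W$ controls $W$, $\p_{x',\theta}W$ and $\eps\p_zW$ in $L^\infty$.

\medskip
\textbf{1. The global estimate.}
Integrating the estimate of Proposition \ref{kreiss} over $\vartheta$ gives an $L^2$ estimate for \eqref{sing} with sources, uniformly in $\eps$. Apply it to the $(x',\theta)$-derivatives of $W$ of order at most $s$. The difference $\tilde A_j(\eps V)-\tilde A_j(0)$ carries a factor $\eps$, so the commutators contain no negative power of $\eps$. By the Moser inequalities, their norms at each $z$, and on the boundary, are at most $C(\delta\|W(z)\|_s+\tn W\|V(z)\|_s)$. Similarly,
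\begin{equation}\label{moser}
\|E(z)\|_l+\|\cR(z)\|_l\le C\big(\|W(z)\|_{l+1}+\tn W\,\|V(z)\|_l\big)\qquad(l\le s-1).
\end{equation}
Hence
\begin{equation}\label{glob}
\|W\|_{L^2H^s}+\|W(0)\|_s+\|E\|_{L^2H^{s-1}}+\|\cR\|_{L^2H^{s-1}}\le C\cN .
\end{equation}

\textbf{2. Everything except the glancing amplitudes.}
Let $W^{(n)}=W-\sum_{n_m\ge n}\Gamma_{m,1}W^*$. We claim that
\begin{equation}\label{hyp}
\|W^{(n)}\|_{L^\infty H^{s_n}}\le C\cN
\end{equation}
for $n=2$, where $s_2=s-3$. The mean is bounded by \eqref{glob}, since $A_d\p_z\underline W=-\underline E$. Decompose $W^*$ by \eqref{resol}. The elliptic part is bounded by \eqref{ell}, and the hyperbolic amplitudes by \eqref{Yest} with $h_1=1$. For $j\ge2$, \eqref{Yest}, \eqref{scales} and \eqref{crit} give
\[
\|\Gamma_{m,j}W^*\|_{L^\infty H^{s-3}}\le\eps^{1/n_m}\|Y_{m,j}\|_{L^\infty H^{s-3}}\le C\eps^{1/n_m}h_{n_m}^{-1/2}\cN\le C\cN .
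\]
This proves the claim.

\medskip
\textbf{3. The normal form.}
Fix $\mu$ and a glancing mode $m$. In this step $n=n_m$, and we drop the index $m$ except on $L_m$. Let $w=P_\mu W^*$ and $E_\mu=P_\mu E^*$. By \eqref{E},
\[
E_\mu=\mathbf P\big(\mathbb Aw+\cM(V)\p_\theta w+f_0\big)-\eps P_\mu\cR^*,\qquad f_0=[P_\mu,\cM(V)]\p_\theta W-\cF(0)w .
\]
Since $I-\Gamma_1$ vanishes on $\ker L_m$, we have $I=\Gamma_1+SL_m$ for some real matrix $S$. Then \eqref{fast} gives
\[
w=\Gamma_1w-\eps S\p_\theta^{-1}(A_d\cD w+E_\mu).
\]
Let $\cB=\pi\mathbf P(\mathbb A\p_\theta^{-1}+\cM(V))S$, an operator of norm $O(\mu)$ on the range of $\mathbf P$. By \eqref{lax},
\begin{align*}
\pi\mathbf P(\mathbb A+\cM(V)\p_\theta)w={}&\mathbf P(\gamma+\cT+\ell(V)\p_\theta)\Gamma_1w-\cD(\eps\cB A_dw)\\
&+\pi\mathbf P\cM(\eps\cD V)SA_dw-\eps\cB E_\mu .
\end{align*}
The last equation of \eqref{ladder} is $c\cD\Gamma_nw=-\pi E_\mu$. It follows that
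\[
b_j=\eps^{(1-j)/n}\Gamma_jw\quad(j<n),\qquad b_n=h_n^{-1}\big(\Gamma_nw-\eps c^{-1}\cB A_dw\big)
\]
satisfy \eqref{block} with $\alpha=\ell(V)$ and
\begin{gather*}
f=-\pi\mathbf P\big(f_0+\cM(\eps\cD V)SA_dw\big),\qquad e_n=\eps\cB E_\mu+\eps\pi P_\mu\cR^*,\\
e_j=-\eps^{1-j/n}\Gamma_jA_d^{-1}E_\mu+\mathbf 1_{j=n-1}\,\eps^{1/n}c^{-1}\p_\theta\cB A_dw\qquad(j<n).
\end{gather*}
Thus $\|e\|\le C\eps^{1/n}(\mu^2\|w\|+\mu\|E_\mu\|+\|P_\mu\cR\|)$. By \eqref{crit} and \eqref{glob},
\begin{equation}\label{ebound}
h_n^{-1/2}\|e\|_{L^2L^2}+\|b_1(0)\|\le C\mu^{2-s}\cN .
\end{equation}
For small $\delta$ we have $|\eps\cD V|\le1$ and $|\alpha|+|\p_\theta\alpha|\le1$. In particular,
\begin{equation}\label{fbound}
\|f\|\le C_0\|P_\mu W\|+C_0\|[P_\mu,\cM(V)]\p_\theta W\| .
\end{equation}

\textbf{4. Descent through the scales.}
Now let $n\in\{2,3\}$ denote the scale, assume \eqref{hyp} for this $n$, and put $\rho_\mu=h_n\mu^6$.

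Split $V$ into $\sum_{\mu'\le\mu/32}P_{\mu'}V$ and the remainder. The commutator with the first part sees only frequencies of $W$ comparable to $\mu$, and it gains $\mu^{-1}$ from the kernel of $P_\mu$. For the remainder we bound the two terms of the commutator separately. At each $z$ this gives
\[
\|[P_\mu,\cM(V)]\p_\theta W\|\le C\delta\sum_{\mu/4\le\mu'\le4\mu}\|P_{\mu'}W\|+C\tn W\sum_{\mu'>\mu/32}\|P_{\mu'}V\| .
\]
By \eqref{scales}, $|\cdot|_{\rho_\mu}\le C(\mu'/\mu)^3|\cdot|_{\rho_{\mu'}}$ for $\mu'>\mu/32$. Since $s_n>3$,
\[
\mu^{s_n}\big|[P_\mu,\cM(V)]\p_\theta W\big|_{\rho_\mu}\le C\delta[W]_n+C\tn W[V]_n\le C\cN .
\]
If $n_m\ge n$, then $\rho_\mu\ge h_{n_m}\mu^6$, so Lemma \ref{local} applies to $b_1=P_\mu\Gamma_{m,1}W^*$. With \eqref{ebound} and \eqref{fbound} it yields
\[
[\Gamma_{m,1}W^*]_n\le C_0\gamma^{-1}[W]_n+C\cN .
\]
Add these bounds to the bound $[W^{(n)}]_n\le C\cN$, which follows from \eqref{hyp}. For $\gamma$ large we obtain $[W]_n\le C\cN$.

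For $n_m=n$, apply \eqref{Yest} with $l=s_n-7$, followed by \eqref{moser} and \eqref{embed}:
\[
\|\Gamma_{m,1}W^*\|_{L^\infty H^{s_n-7}}\le C\big([W]_n+\tn W[V]_n\big)\le C\cN .
\]
For $n=2$ this proves \eqref{hyp} with $n=3$, because $s_2-7=s_3$. For $n=3$ it then gives $\|W\|_{L^\infty H^q}\le C\cN$. Finally, \eqref{fast} and \eqref{moser} bound $\eps\p_zW$ in $L^\infty H^{q-1}$.
\end{proof}

\subsection{Solution of the nonlinear singular system}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\chi_1$ be smooth, equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Replace $G$ by $\chi_1(t/T)G$, with $T\le1$. This does not change $G$ for $t<T$. As $G$ vanishes to infinite order at $t=0$, the number $\delta_T=\|e^{-\gamma t}G\|_s$ now tends to $0$ with $T$.

Fix $\psi\in C_c^\infty(\R)$ with $\psi(t)=e^{\gamma t}$ on $[0,1]$. Multiplication by $\psi$ is bounded for $\tn\cdot$, uniformly in $\eps$. For the norms $[\cdot]_n$ this follows from \eqref{scales} and the standard bound
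\[
\|P_\mu(\psi P_{\mu'}W)\|\le C_l\min(\mu/\mu',\mu'/\mu)^l\|P_{\mu'}W\|\qquad\text{for every }l.
\]
Let $W^0=0$, and let $e^{\gamma t}W^{k+1}$ solve \eqref{sing} with $V=\psi W^k$. For small $T$, Proposition \ref{linear} gives $\tn{W^k}\le C\delta_T$ for all $k$ by induction.

The difference $W^{k+1}-W^k$ solves a linear problem whose interior and boundary sources are pointwise $O(\delta_T|W^k-W^{k-1}|)$. By the $L^2$ estimate of Step 1, for small $T$ the $W^k$ and their traces converge in $L^2$. The limit $W$ inherits the bounds, and $U_\eps=e^{\gamma t}W$ solves the singular system for $t<T$.

It remains to bound the support. Let $\varrho(y,z)$ be the distance to the spatial support of $G$. For $\kappa,R>0$, the function $e^{\kappa\min(\varrho,R)}U_\eps$ solves the same linear problem up to a zero order term of size $O(\kappa)$. The $L^2$ estimate with weight $e^{-C_1\kappa t}$ absorbs this term when $C_1$ is a large constant. Letting $R\to\infty$ and then $\kappa\to\infty$ shows that $U_\eps=0$ where $\varrho>C_1t$.
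\end{proof}

\section{Error analysis}\label{error}

We now prove parts (ii) and (iii) of Theorem \ref{main} from part (i). Norms are taken on $\Omega_T$. We use \eqref{fast} and \eqref{E} with $\gamma=0$ and $V=W=U_\eps$, so $E$ and $\cR$ are bounded in $L^\infty H^{r+2}$. Limits are taken along arbitrary sequences $\eps\to0$, and $z_\eps\gg h$ means $z_\eps/h\to\infty$.

\subsection{The exact amplitudes}

Define $a^\eps(z)\in\bH^r_T$ by $a_0^\eps=\underline{U_\eps}$ and $a_m^\eps=Y_{m,1}$. By (i) and Rellich's theorem, all $a^\eps(z)$ lie in one compact subset of $\bH^r_T$. Lemma \ref{normal} with $l=r$ shows that all $Y_{m,j}$ are bounded in $L^\infty H^r$. Together with \eqref{Yeq}, the equation $A_d\p_za_0^\eps=-\underline E$, \eqref{resol} and \eqref{ell}, this gives
\begin{gather}
\|h_{n_m}\p_za^\eps_m\|_{L^\infty H^r}\le C\qquad(0\le m\le M),\label{lip}\\
U_\eps(z)=\cU[a^\eps(z)](\cdot,z/\eps)+\cS(z/\eps)U_\eps(0)+O(\eps^{1/3})\quad\text{in }L^\infty H^r.\label{decomp}
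\end{gather}

\begin{lem}\label{aver}
Let $n\in\{1,2,3\}$. Suppose that $a^\eps(z_\eps+h_nX)\to a(X)$ in $\bH^r_T$, locally uniformly on an open interval on which $(z_\eps+h_nX)/\eps\to\infty$. Then $c_m\p_\theta^{1-n}\p_X^na_m+\cP_m(a)=0$ on that interval whenever $n_m=n$.
\end{lem}

\begin{proof}
Put $z=z_\eps+h_nX$. For $m\ge1$, eliminate $Y_{m,2},\dots,Y_{m,n}$ from \eqref{Yeq}. The sources with $j<n$ tend to zero, so
\[
c_m\p_X^na^\eps_m+\p_\theta^{n-1}\pi_mE^*(z,\theta-\omega_mz/\eps)\to0
\]
in distributions. By \eqref{decomp}, $U_\eps(z)=\cU[a(X)](\cdot,z/\eps)+o(1)$ in $H^r$, locally uniformly in $X$. Hence $\pi_mE^*(z,\theta-\omega_mz/\eps)=F(X,z/\eps)+o(1)$ in $H^{r-1}$. Here $F(X,\cdot)$ is almost periodic, depends continuously on $X$, and has mean value $\cP_m(a(X))$.

Since $h_n/\eps\to\infty$, the function $e^{i\kappa z/\eps}$ tends weakly to $0$ in $X$ for each $\kappa\ne0$. Approximating $F$ uniformly by trigonometric polynomials in its second argument, we find $F(X,z/\eps)\rightharpoonup\cP_m(a(X))$. For $m=0$, argue in the same way from $A_d\p_za_0^\eps=-\underline E$.
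\end{proof}

\subsection{Compactness on each scale}

Estimate \eqref{lip} gives equicontinuity of all amplitudes only on the finest scale. The next proposition uses uniqueness to carry it to the coarser scales. The condition $z_\eps\gg h_4$ is understood to be empty.

\begin{prop}\label{equi}
Let $n\in\{1,2,3\}$ and $z_\eps,z'_\eps\gg h_{n+1}$.

(a) If $n_m>n$, then $\cP_m(a^\eps(z_\eps))\to0$.

(b) If $z_\eps-z_\eps'=o(h_n)$, then $a^\eps(z_\eps)-a^\eps(z_\eps')\to0$ in $\bH^r_T$.

(c) A subsequence of $X\mapsto a^\eps(z_\eps+h_nX)$ converges locally uniformly on $[0,\infty)$ to a bounded continuous solution of \eqref{Pn}. If $z_\eps\gg h_n$, the same holds on $\R$.
\end{prop}

\begin{proof}
For each $n$, (a) and (b) imply (c). Indeed, by (b) the rescaled maps are asymptotically equicontinuous, and they take values in a compact set. The Arzel\`a--Ascoli argument gives a continuous limit. The three lines of \eqref{Pn} follow from \eqref{lip}, Lemma \ref{aver} and (a), in that order.

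For $n=3$, (a) is empty and (b) follows from \eqref{lip}. Assume the proposition for some $n\in\{2,3\}$, and let $z_\eps,z_\eps'\gg h_n$. We prove (a) and (b) for $n-1$.

Let $a(X)$ be a limit on $\R$ given by (c). Each translate of $a$ solves \eqref{Pn}, and has the same components with $n_m<n$. By Proposition \ref{uniq}(i), $a$ is constant. Hence $\cP_m(a(0))=0$ for all $n_m\ge n$. This applies to every subsequence, so (a) holds for $n-1$.

Now let $z_\eps-z_\eps'=o(h_{n-1})$. Let $a$ and $a'$ be limits of $a^\eps(z_\eps)$ and $a^\eps(z'_\eps)$ along a common subsequence. By \eqref{lip}, $a_m=a'_m$ for $n_m<n$. By the previous paragraph, $a$ and $a'$ are constant solutions of \eqref{Pn}. Proposition \ref{uniq}(i) gives $a=a'$, which proves (b) for $n-1$.
\end{proof}

\subsection{Convergence of the expansion}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
\textbf{Construction of the profiles.}
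Apply Proposition \ref{equi}(c) with $z_\eps=(h_nh_{n+1})^{1/2}$ for $n=1,2$, and with $z_\eps=0$ for $n=3$. Along a subsequence we obtain solutions $\sigma^1,\sigma^2,\sigma^3$ of \eqref{Pn} on $[0,\infty)$, and $\sigma^1$ has compact support. By Proposition \ref{equi}(b),
\begin{equation}\label{conv}
a^\eps(z_\eps)\to\sigma^n(X)\qquad\text{whenever }z_\eps/h_n\to X\in[0,\infty)\text{ and }z_\eps\gg h_{n+1}.
\end{equation}
By \eqref{lip}, $a^\eps_m(0)\to\sigma^n_m(0)$ for every $n\ge n_m$. This gives the last condition in \eqref{BC}.

We may also assume that $U_\eps(0)\to U^0$ in $H^r$. Then $B(0)U^0=G$, and \eqref{decomp} gives
\[
U^0=\sum_{m\ge0}\sigma_m^{n_m}(0)+\cS(0)U^0 .
\]
Taking Fourier coefficients, we obtain \eqref{gm} and the rest of \eqref{BC}, with $g_e=\cS(0)U^0$. So the profile equations are solved. By Proposition \ref{uniq}(ii) the solution is unique. Hence \eqref{conv} and $U_\eps(0)\to U^0$ hold without passing to a subsequence.

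\medskip
\textbf{Decay of the layers.}
Let $n\in\{2,3\}$ and $X_j\to\infty$. By \eqref{conv} we can choose $\eps_j\to0$ so that $z_j=h_n(\eps_j)X_j$ satisfies
\[
\|a^{\eps_j}(z_j)-\sigma^n(X_j)\|_r\le1/j,\qquad z_j\le h_{n-1}(\eps_j)/j .
\]
As $z_j\gg h_n$, \eqref{conv} at level $n-1$ gives $a^{\eps_j}(z_j)\to\sigma^{n-1}(0)$. Thus $\sigma^n(X_j)\to\sigma^{n-1}(0)$, and (ii) is proved.

\medskip
\textbf{Uniform convergence.}
We show that $a^\eps(z_\eps)-\sigma^\eps(z_\eps)\to0$ for any sequence $z_\eps\ge0$. We may assume that each ratio $z_\eps/h_n$ has a limit in $[0,\infty]$. If $z_\eps\to\infty$, both terms tend to $0$, by (ii) and the bound on the supports.

Otherwise let $n$ be the largest index for which the limit $X$ of $z_\eps/h_n$ is finite. Then $a^\eps(z_\eps)\to\sigma^n(X)$ by \eqref{conv}. In \eqref{comp}, the brackets of index greater than $n$ tend to $0$ by (ii). The arguments of the profiles of index less than $n$ tend to $0$, so the remaining terms telescope in the limit to $\sigma^n(X)$.

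Hence $\sup_z\|a^\eps(z)-\sigma^\eps(z)\|_r\to0$. Moreover, $\cS(Z)U_\eps(0)\to\cS(Z)g_e$ in $H^r$, uniformly in $Z\geq0$. Comparing \eqref{decomp} with \eqref{ansatz} proves (iii). The $L^\infty$ statements follow from Sobolev embedding.
\end{proof}

\section{Failure at nonadmissible frequencies}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Lemma \ref{stable}, $\dim\E'<p$. Choose $\mathbf e\in\C^p\setminus B(0)\E'$. Choose a real $\psi\in C_c^\infty(\R^d)$ that vanishes for $t\le0$ and has $\Psi_T:=\|\psi\|_{L^2(t<T)}>0$ for all $T>0$. Let
\[
G=2\psi(x')\operatorname{Re}(e^{i\theta}\mathbf e).
\]
Suppose that, along a sequence $\eps\to0$, there are solutions on $\{t<T\}$ with $|\eps\nabla u_\eps|\le\Lambda$. Decreasing $T$, we may assume $|\eps u_\eps|\le\Lambda T\le\delta_0$ and $1/T\ge\gamma_0(\Lambda)$. Below, norms are taken on $\{t<T\}$, and $C$ depends on $\Lambda$ but not on $T$ or $\eps$.

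Since $|(A_j(\eps u_\eps)-A_j)\p_ju_\eps|\le C|u_\eps|$, Proposition \ref{kreiss} with $\gamma=1/T$ gives
\begin{equation}\label{neg}
\|u_\eps|_{z=0}\|_{L^2}\le C\Psi_T,\qquad\|u_\eps\|_{L^2}+\|L(\p)u_\eps\|_{L^2}\le CT^{1/2}\Psi_T .
\end{equation}
Let $w_\eps=e^{-i\beta\cdot x'/\eps}u_\eps$, and let $w_0$ be a weak $L^2$ limit of $w_\eps|_{z=0}$. On the boundary, $(B(\eps u_\eps)-B(0))u_\eps$ is $O(\eps)$ in $L^1$. Therefore $B(0)w_0=\psi\mathbf e$.

\medskip
\textbf{The trace generates a bounded wave.}
For $\chi\in C_c^\infty(\{t<T\})$ put $F_\eps(z)=\int w_\eps\chi\,dx'$. If $\beta_j\ne0$, then
\[
F_\eps(z)=\frac1{i\beta_j}\int e^{-i\beta\cdot x'/\eps}\,\p_j(\eps u_\eps\chi)\,dx',
\]
so $F_\eps$ is bounded uniformly in $z$ and $\eps$. By \eqref{neg}, $F_\eps'-i\eps^{-1}HF_\eps$ is bounded in $L^2(\R_+)$. Duhamel's formula then gives $F_\eps(\eps Z)\to e^{iZH}\int w_0\chi\,dx'$ for each $Z\ge0$. This limit is bounded in $Z$. As $\chi$ is arbitrary, $w_0\in\E^+\oplus\bigoplus_mK_m$ almost everywhere, and hence
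\begin{equation}\label{inE}
w_0-\sum_{m\in\cO}\Gamma_{m,1}w_0\in\E' .
\end{equation}

\textbf{The outgoing traces are small.}
Let $m\in\cO$ and $a_\eps=e^{-i\phi_m/\eps}u_\eps$. Then
\[
i\eps^{-1}L_ma_\eps+L(\p)a_\eps=e^{-i\phi_m/\eps}L(\p)u_\eps .
\]
A weak limit $a$ of $a_\eps$ takes values in $K_m$. Applying $\pi_m$ shows that $\p_z\Gamma_{m,1}a_\eps$ is bounded in $L^2_zH^{-1}_{x'}$, so $a|_{z=0}=\Gamma_{m,1}w_0$. By \eqref{lax} and \eqref{neg},
\[
\|(\cT_m+c_m\p_z)a\|_{L^2}\le CT^{1/2}\Psi_T,\qquad a=0\ \text{ for }t<0 .
\]
Since $c_m<0$, the backward characteristic from a boundary point stays in $z\ge0$, and it reaches $t=0$ within time $T$. Integrating along it gives $\|\Gamma_{m,1}w_0\|_{L^2}\le CT\Psi_T$.

Now apply $B(0)$ to \eqref{inE}. We obtain
\[
\operatorname{dist}(\mathbf e,B(0)\E')\,\Psi_T\le CT\Psi_T,
\]
which is false for small $T$.

Finally, let the $A_j$ be constant and suppose instead that $|u_\eps|\le\Lambda$. For small $\eps$, \eqref{neg} follows from Proposition \ref{kreiss} with $v=0$, because the nonlinear terms are $O(\eps\Lambda|u_\eps|)$. The functions $F_\eps$ are again uniformly bounded, and the rest of the argument is unchanged.
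\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} S. Benzoni-Gavage and D. Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.

\bibitem{CP} J. Chazarain and A. Piriou, \emph{Introduction to the Theory of Linear Partial Differential Equations}, North-Holland, 1982.

\bibitem{CGW} J.-F. Coulombel, O. Gu\`es and M. Williams, Resonant leading order geometric optics expansions for quasilinear hyperbolic fixed and free boundary problems, \emph{Comm. Partial Differential Equations} 36 (2011).

\bibitem{H} M. Hernandez, Resonant leading term geometric optics expansions with boundary layers for quasilinear hyperbolic boundary problems, \emph{Comm. Partial Differential Equations} 40 (2015); arXiv:1207.3857.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Coherent and focusing multidimensional nonlinear geometric optics, \emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995).

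\bibitem{Ki} C. Kilque, Weakly nonlinear multiphase geometric optics for hyperbolic quasilinear boundary value problems: construction of a leading profile, arXiv:2103.14305.

\bibitem{Kr} H.-O. Kreiss, Initial boundary value problems for hyperbolic systems, \emph{Comm. Pure Appl. Math.} 23 (1970).

\bibitem{Lax} P. D. Lax, Asymptotic solutions of oscillatory initial value problems, \emph{Duke Math. J.} 24 (1957).

\bibitem{MMT} J. Marzuola, J. Metcalfe and D. Tataru, Quasilinear Schr\"odinger equations I: small data and quadratic interactions, \emph{Adv. Math.} 231 (2012).

\bibitem{M1} G. M\'etivier, The block structure condition for symmetric hyperbolic systems, \emph{Bull. London Math. Soc.} 32 (2000).

\bibitem{M2} G. M\'etivier, On the $L^2$ well posedness of hyperbolic initial boundary value problems, \emph{Ann. Inst. Fourier} 67 (2017), 1809--1863.

\bibitem{WW} J. Wang and M. Williams, Propagation of nonlinear pulses near diffractive points of any order, arXiv:2604.27662.

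\bibitem{W96} M. Williams, Nonlinear geometric optics for hyperbolic boundary problems, \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{W00} M. Williams, Boundary layers and glancing blow-up in nonlinear geometric optics, \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000), 383--432.

\bibitem{W02} M. Williams, Singular pseudodifferential operators, symmetrizers, and oscillatory multidimensional shocks, \emph{J. Funct. Anal.} 191 (2002).

\end{thebibliography}
\end{document}
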